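\documentclass[a4paper,12pt,centertags]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\ep}{\epsilon}
\newcommand{\scalar}[1]{\langle #1\rangle}

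\begin{document}
\title[An Onsager threshold for the densities]
{An Onsager--type threshold for the densities of the Euler and Navier--Stokes equations with degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60H15; Secondary 35Q31, 35Q30, 60G30, 76F02}
\keywords{Density of laws, hypoellipticity, Euler equations, inviscid limit, Besov spaces, convex integration.}

\begin{abstract}
We prove a H\"ormander theorem for weak solutions of the three dimensional Euler and Navier--Stokes equations with degenerate noise, with bounds that do not depend on the viscosity. If the velocity has more than $1/5$ of a derivative in $L^3$, then twelve forced modes give a density to every non--constant polynomial of the Fourier modes. An infinite, arbitrarily sparse, set of forced modes gives joint densities.

The exponent $1/5$ is sharp: below it there are Euler flows for which a mode reached by the noise has a purely atomic law. Moreover, for every exponent below $1/3$ there are Euler flows with a singular finite dimensional projection, although H\"ormander's condition holds. In both examples the intensity of the noise depends on time.
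\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine how much regularity a three dimensional fluid needs in order to transmit randomness from the modes that are forced to those that are not. We study
\begin{equation}\label{e:nse}
  \begin{cases}
    \dot u-\nu\Delta u+(u\cdot\nabla)u+\nabla p=\dot\eta,\\
    \Div u=0,
  \end{cases}
\end{equation}
on the torus, where $\dot\eta$ is a Gaussian noise, white in time, that may act on a few Fourier modes only. The viscosity $\nu\in[0,1]$ may vanish.

Debussche and Romito \cite{DebRom2014}, developing an idea of Fournier and Printems \cite{FouPri2010}, proved that finite dimensional projections of weak solutions of the Navier--Stokes equations have densities. Romito \cite{Rom2015} showed that these densities are H\"older continuous. In these results the noise acts directly on every direction under observation, and the nonlinearity is a perturbation.

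When the observed modes are not forced, a density can only be produced by the nonlinearity. This is the hypoelliptic problem. It was solved for the Galerkin approximations in \cite{Rom2004}, and for the two dimensional Navier--Stokes equations by Mattingly and Pardoux \cite{MatPar2006}, see also \cite{AKSS2007}. Their arguments differentiate the solution with respect to the noise. This is not possible for weak solutions of the three dimensional Euler equations, which are not determined by the noise \cite{HZZ2022}, and no bound on such derivatives is expected to survive the inviscid limit. We are not aware of earlier density results for unforced modes in this regime.
\medskip

We show that, as for the conservation of energy, the answer depends on a critical exponent. Let $u$ have $\theta$ derivatives. In a short time $\ep$ the noise moves a forced mode by $\ep^{1/2}$. Through the interaction of a forced mode with the present state of the fluid, it moves an unforced mode by $\ep^{3/2}$. Every other effect of the noise is of order $\ep^2$. In the same time the small scales, over which we have no control, can alter the motion of a mode by
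\[
  \ep^{\frac{1+\theta}{1-\theta}}.
\]
This equals $\ep^{3/2}$ when $\theta=\frac15$, and $\ep^2$ when $\theta=\frac13$.

Accordingly, for $\theta>\frac15$ we prove that the law of the solution is regular along the noise and along its first brackets with the drift. An induction then gives a density to every scalar observable that is reached by the noise, however many interactions separate it from the forced modes (Theorem~\ref{t:scalar}). Under a rank condition we obtain joint densities (Theorem~\ref{t:vector}). The regularity we need is much less than the value $\theta=\frac13$ predicted by Kolmogorov's theory, and the bounds are uniform in $\nu$.

Conversely (Theorem~\ref{t:sharp}), for $\theta<\frac15$ the small scales can absorb the noise and make a Fourier mode a discrete random variable. For every $\theta<\frac13$ they can make a joint law singular. So for $\frac15<\theta<\frac13$ H\"ormander's condition is sufficient for scalar observables, but not for vector ones.
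\medskip

The exponent $\frac{2\theta}{1-\theta}$ for the regularity in time of the energy is due to Isett \cite{Ise2013}, on the basis of the commutator estimate of \cite{CET1994}. Isett and Oh \cite{IseOh2014} proved that it is optimal for $\theta<\frac15$. We use a stochastic version of this estimate for general quadratic observables. The comparison with a conditionally Gaussian variable comes from \cite{FouPri2010,DebRom2014,Rom2018}. The induction on brackets plays the role, at a fixed time, of the quadratic variation argument of \cite{MatPar2006}. The counterexamples rest on the scheme of De~Rosa and Haffter \cite{DerHaf2022}, a version localised in time of \cite{Ise2018,BDSV2019}.

Two limitations should be stated. Uniformity in $\nu$ is obtained under a bound on the structure functions, of the kind used in \cite{CheGli2012}, and we do not prove that bound. In the counterexamples the noise is switched off on a deterministic sequence of intervals, which the positive results allow. We do not claim that these examples satisfy an energy inequality, or that they are vanishing viscosity limits.

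\section{Main results}

\subsection{Notations}

We work on $(\R/2\pi\Z)^3$. We write $\|\cdot\|_p$ for the $L^p$ norm, $\scalar{\cdot,\cdot}$ for the $L^2$ product, and $\delta_yu=u(\cdot+y)-u$. Let $H$ be the space of square summable divergence free fields with zero mean, $\Pi$ the Leray projector, and $B(u,v)=\Pi(u\cdot\nabla v)$. For $k\in\Z^3\setminus\{0\}$ set
\[
  H_k=\{b\cos(k\cdot x)+b'\sin(k\cdot x):\ b,b'\perp k\},
\]
and let $\Tc$ be the algebraic span of the spaces $H_k$. The letter $F$ always denotes a finite dimensional subspace of $\Tc$, and $\pi_F$ the orthogonal projection onto it. A \emph{polynomial} is a function $P(\pi_Fu)$, with $P$ a polynomial on some $F$. For $\alpha\in(0,1)$ the norm of $B^\alpha_{1,\infty}(\R^d)$ is $\|f\|_1+\sup_{|y|\le1}|y|^{-\alpha}\|\delta_yf\|_1$.

\subsection{The equations}

The noise is
\[
  \eta(t)=\sum_je_j\int_0^ta(s)\,d\beta_j(s),
\]
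where the sum is finite or countable, $e_j\in H_{k_j}$, $\sum_j\|e_j\|_{H^n}^2<\infty$ for every $n$, and $a:[0,\infty)\to[0,1]$ is deterministic and measurable. The case of main interest is $a\equiv1$. For $\phi\in\Tc$ let
\[
  Q_\phi(u)=\scalar{u\otimes u,\nabla\phi}=-\scalar{B(u,u),\phi}.
\]

\begin{definition}\label{d:sol}
A solution of \eqref{e:nse} is an adapted, weakly continuous, $H$--valued process $u$, on a probability space with a filtration $(\Fc_s)$ for which $(\beta_j)$ is a cylindrical Wiener process, such that for every $\phi\in\Tc$ and $s\le t$,
\[
  \scalar{u(t)-u(s),\phi}=\int_s^t\bigl(Q_\phi(u)+\nu\scalar{u,\Delta\phi}\bigr)\,dr+\scalar{\eta(t)-\eta(s),\phi}.
\]
\end{definition}

No uniqueness, Markov property or approximation procedure is required. Set
\[
  L_ju=B(e_j,u)+B(u,e_j).
\]
Both $L_j$ and its adjoint $L_j^\star$ map $\Tc$ into itself, so $\pi_FL_ju$ is defined for all $u\in H$. Let $\Rc$ be the smallest subspace of $\Tc$ that contains every $e_j$ and is invariant under every $L_j$. This is the space of the directions \emph{reached by the noise}, as in \cite{MatPar2006}.

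\subsection{Assumptions}

Fix the time of observation $t>0$ and $\ep_0\in(0,1\wedge t]$. We assume that the noise is active just before $t$, namely that for some $c_0>0$,
\begin{equation}\label{a:active}
  \int_{t-\ep}^ta(s)^2\,ds\ge c_0\ep,\qquad 0<\ep\le\ep_0.
\end{equation}
On the solution we assume that for all $s\in[t-\ep_0,t]$ and $y\in\R^3$,
\begin{equation}\label{a:structure}
  \begin{gathered}
    \E\|u(s)\|_3^3+\nu\E\|\nabla u(s)\|_2^2\le M,\\
    \E\|\delta_yu(s)\|_2^2\le M|y|^{\zeta_2},\qquad
    \E\|\delta_yu(s)\|_3^3\le M|y|^{\zeta_3},
  \end{gathered}
\end{equation}
where the gradient term is absent if $\nu=0$, and
\begin{equation}\label{a:exponents}
  0<\zeta_2\le2,\qquad 0<\zeta_3<1,\qquad \zeta_2+\zeta_3>1.
\end{equation}
A solution with $\theta$ derivatives in $L^3$ has $\zeta_p=p\theta$, and the last inequality reads $\theta>\frac15$. The restriction $\zeta_3<1$ is harmless, since $\zeta_3$ can be lowered.

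Constants are called \emph{uniform} if they depend only on $(e_j)$, $\ep_0$, $c_0$, $M$, $\zeta_2$, $\zeta_3$ and on the observable under study. In particular they depend neither on $\nu\in[0,1]$ nor on the solution. In Sections~\ref{s:expansion} and~\ref{s:densities} the symbol $\lesssim$ hides a uniform constant.

\subsection{Main results}

\begin{theorem}\label{t:scalar}
Assume \eqref{a:active}--\eqref{a:exponents} and $\pi_F\Rc=F$. For every non--constant polynomial $P$ on $F$, the random variable $P(\pi_Fu(t))$ has a density $f$. There are uniform $\alpha,C>0$ such that $\|f\|_{B^\alpha_{1,\infty}}\le C$.
\end{theorem}

In particular the law of $\pi_Fu(t)$ charges no algebraic hypersurface.

\begin{theorem}\label{t:vector}
Assume \eqref{a:active}--\eqref{a:exponents} and $\Rc=\Tc$. Suppose that for at least one $v\in\Tc$,
\begin{equation}\label{a:rank}
  \Span\{\pi_Fe_j,\ \pi_FL_jv:\ j\ge1\}=F.
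\end{equation}
Then $\pi_Fu(t)$ has a density $f$, and $\|f\|_{B^\alpha_{1,\infty}(F)}\le C$ for uniform $\alpha,C>0$.
\end{theorem}

We say that the wave vector $k$ is \emph{forced} if $H_k\subset\Span\{e_j\}$.

\begin{corollary}\label{c:modes}
Assume \eqref{a:active}--\eqref{a:exponents}, and let the three coordinate unit vectors be forced (twelve real modes).
\begin{enumerate}
\item The conclusion of Theorem~\ref{t:scalar} holds for every non--constant polynomial.
\item If moreover there are infinitely many forced wave vectors outside each line through the origin, the conclusion of Theorem~\ref{t:vector} holds for every $F$.
\end{enumerate}
\end{corollary}

\begin{remark}[the inviscid limit]
Let $a\equiv1$, and let $(u^\nu)_{\nu\in(0,1]}$ be stationary solutions that satisfy the mean energy inequality $2\nu\E\|\nabla u^\nu\|_2^2\le\sum_j\|e_j\|_2^2$. Suppose that
\[
  \sup_\nu\E\|\delta_yu^\nu\|_3^3\le C|y|^\zeta\qquad\text{for some }\zeta>\tfrac35,
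\]
whereas Kolmogorov's theory predicts $\zeta=1$. By the H\"older inequality and the zero mean condition, \eqref{a:structure} and \eqref{a:exponents} hold uniformly in $\nu$. The densities above are then tight and bounded in $B^\alpha_{1,\infty}$, hence relatively compact in $L^1$. Thus along sub--sequences $\nu\to0$ the laws converge in total variation, and the limits have densities.

For fixed $\nu$ it is enough that $\E[\|u\|_2\|\nabla u\|_2^2]<\infty$. Indeed $\|\delta_yu\|_3^3\le C|y|^{1/2}\|u\|_2\|\nabla u\|_2^2$, so that one can take $\zeta_2=2$ and $\zeta_3=\frac12$.
\end{remark}

We turn to optimality. A field is \emph{planar} if it does not depend on $x_3$ and its third component vanishes. Set
\begin{equation}\label{e:intensity}
  t_n=1-2^{-n},\qquad I_n=[t_n,t_n+2^{-n-2}],\qquad
  a=\begin{cases}0&\text{on }\bigcup_{n\ge1}I_n,\\1&\text{elsewhere}.\end{cases}
\end{equation}
This intensity satisfies \eqref{a:active} at $t=1$, with $c_0=\frac14$ and $\ep_0=\frac12$.

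\begin{theorem}\label{t:sharp}
Let $\nu=0$, let the noise consist of finitely many planar modes $e_1,\dots,e_m$, and let $a$ be given by \eqref{e:intensity}. Call \emph{$C^\theta$ solution} a solution on $[0,1]$ that is adapted to the filtration of the noise, starts from $0$, and satisfies $\E\sup_{[0,1]}\|u\|_{C^\theta}^p<\infty$ for all $p$.
\begin{enumerate}
\item Let $0<\theta<\frac15$, and let $\phi\in\Tc$ be a planar unit vector orthogonal to $e_1,\dots,e_m$. There is a $C^\theta$ solution such that $\scalar{u(1),\phi}$ is almost surely a dyadic rational.
\item There is a space $F$ of planar fields with the following property. For every $0<\theta<\frac13$ there is a $C^\theta$ solution such that the law of $\pi_Fu(1)$ is singular with respect to the Lebesgue measure on $F$.
\end{enumerate}
\end{theorem}

Take for instance the four planar modes with wave vectors $(1,0,0)$ and $(1,1,0)$. Then $\Rc$ consists of all planar elements of $\Tc$, see \cite{MatPar2006,HaiMat2006}. By Theorem~\ref{t:scalar}, for this same noise $\scalar{u(1),\phi}$ has a density for every $C^\theta$ solution with $\theta>\frac15$. So the constant $1$ in \eqref{a:exponents} cannot be lowered. For $\frac15<\theta<\frac13$, the singular law in (2) is such that all its one dimensional projections have a density.

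\section{Short time expansion of the solution}\label{s:expansion}

In this section we assume \eqref{a:structure} and \eqref{a:exponents}, and set
\[
  \gamma=\frac{\zeta_2}{1+\zeta_2-\zeta_3}\in\Bigl(\frac12,1\Bigr).
\]
The inequality $\gamma>\frac12$ is equivalent to $\zeta_2+\zeta_3>1$. We fix a smooth symmetric matrix field $S$ and write $Q(w)=\scalar{Sw,w}$. The observable $Q_\phi$ corresponds to the symmetric part of $\nabla\phi$.

\subsection{The flux of a quadratic observable}

Unlike the energy, $Q$ feels the pressure. The next lemma shows that one can still put the derivative on the factor of lowest frequency.

\begin{lemma}\label{l:trilinear}
For smooth $f,g,h\in H$ let $\Lambda(f,g,h)=\scalar{B(f,g),Sh}$, and let $\Gamma$ be the sum of $\Lambda$ over the six permutations of its arguments. Then
\[
  |\Gamma(f,g,h)|\lesssim\|\nabla f\|_3\|g\|_3\|h\|_3.
\]
\end{lemma}
\begin{proof}
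The projector $\Pi$ is bounded on $L^{3/2}$ and $L^3$, and commutes with derivatives. Also $\|f\|_3\lesssim\|\nabla f\|_3$. This bounds $\Lambda(g,f,h)$ and $\Lambda(h,f,g)$ directly, and $\Lambda(g,h,f)$ and $\Lambda(h,g,f)$ after an integration by parts.

For the last two terms let $\Pi^\perp=I-\Pi$. Since $\Div(f\cdot\nabla g)=\Div(g\cdot\nabla f)$, we have $\Pi^\perp(f\cdot\nabla g)=\Pi^\perp(g\cdot\nabla f)$. Since $f$ is divergence free and $S$ is symmetric,
\[
  \Lambda(f,g,h)+\Lambda(f,h,g)
  =-\scalar{(f\cdot\nabla S)g,h}
   -\scalar{\Pi^\perp(g\cdot\nabla f),Sh}
   -\scalar{\Pi^\perp(h\cdot\nabla f),Sg}.
\]
Each term on the right has the required bound.
\end{proof}

Let $\rho$ be an even, non--negative, compactly supported mollifier. Write $w_\ell=\rho_\ell\star w$ and $R_\ell[w]=(w\otimes w)_\ell-w_\ell\otimes w_\ell$. The identity of \cite{CET1994} gives, for $p=2,3$,
\begin{equation}\label{e:cet}
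  \|R_\ell[w]\|_{p/2}\lesssim\int\rho(y)\|\delta_{\ell y}w\|_p^2\,dy.
\end{equation}

\begin{lemma}\label{l:flux}
For $\ell=2^{-N}$, $N\ge0$, and $u=u(s)$ with $s\in[t-\ep_0,t]$,
\[
  \E|\scalar{B(u,u)_\ell,Su_\ell}|\lesssim\ell^{\zeta_3-1}.
\]
\end{lemma}
\begin{proof}
We have $B(u,u)_\ell=B(u_\ell,u_\ell)+\Pi\Div R_\ell[u]$. By \eqref{a:structure} and \eqref{e:cet},
\[
  \E\|R_\ell[u]\|_{3/2}^{3/2}\lesssim\ell^{\zeta_3},\qquad
  \E\|\nabla u_\ell\|_3^3\lesssim\ell^{\zeta_3-3}.
\]
So the second term contributes at most $\E[\|R_\ell[u]\|_{3/2}\|\nabla u_\ell\|_3]\lesssim\ell^{\zeta_3-1}$.

For the first term write $u_\ell=\sum_{n=0}^Nw_n$, where $w_0=\rho_1\star u$ and $w_n=u_{2^{-n}}-u_{2^{1-n}}$. Then $\E\|w_n\|_3^3+2^{-3n}\E\|\nabla w_n\|_3^3\lesssim2^{-n\zeta_3}$. As $\Gamma$ is symmetric, Lemma~\ref{l:trilinear} and the H\"older inequality yield
\[
  \E|\Lambda(u_\ell,u_\ell,u_\ell)|
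  \lesssim\sum_{n_1\le n_2\le n_3\le N}2^{n_1}2^{-\frac{\zeta_3}3(n_1+n_2+n_3)}
  \lesssim2^{N(1-\zeta_3)}.\qedhere
\]
\end{proof}

\subsection{The expansion}

Fix $\ep\le\ep_0$. Set $s_0=t-\ep$, $u^0=u(s_0)$, and for $s\in[s_0,t]$,
\[
  z(s)=\eta(s)-\eta(s_0),\qquad v(s)=u(s)-z(s).
\]
Then $\E\|z(s)\|_{H^3}^3\lesssim\ep^{3/2}$. Moreover $\partial_sv=-B(u,u)+\nu\Delta u$ in $H^{-3}$, so that
\begin{equation}\label{e:weakinc}
  \E\|v(s)-u^0\|_{H^{-3}}^{3/2}\lesssim\ep^{3/2}.
\end{equation}

\begin{lemma}\label{l:quadratic}
For every $s\in[s_0,t]$,
\[
  \E\bigl|Q(u(s))-Q(u^0)-2\scalar{Su^0,z(s)}\bigr|\lesssim\ep^\gamma.
\]
\end{lemma}
\begin{proof}
The quantity to be estimated equals
\[
  \bigl(Q(v(s))-Q(u^0)\bigr)+2\scalar{v(s)-u^0,Sz(s)}+Q(z(s)).
\]
By \eqref{e:weakinc} the last two terms are $O(\ep)$ in $L^1(\Omega)$. For the first one we mollify. Since $\rho$ is even,
\[
  Q(w)-Q(w_\ell)=\scalar{S,R_\ell[w]}+\scalar{S-S_\ell,w\otimes w},\qquad
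  \|S-S_\ell\|_\infty\lesssim\ell^2.
\]
By \eqref{e:cet} and the smoothness of $z$, we get $\E|Q(w)-Q(w_\ell)|\lesssim\ell^{\zeta_2}$ both for $w=u^0$ and for $w=v(s)$. The path $v_\ell$ is absolutely continuous, starts from $u^0_\ell$, and
\[
  \frac{d}{ds}Q(v_\ell)=2\scalar{Su_\ell-Sz_\ell,\,-B(u,u)_\ell+\nu\Delta u_\ell}.
\]
The terms containing $z_\ell$ are bounded by a multiple of $\|z\|_{H^3}(1+\|u\|_2^2)$. The remaining viscous term is bounded by a multiple of $\nu\|\nabla u\|_2^2$. Both have bounded mean. With Lemma~\ref{l:flux} we obtain
\[
  \E|Q(v(s))-Q(u^0)|\lesssim\ell^{\zeta_2}+\ep\,\ell^{\zeta_3-1}.
\]
Choose $\ell$ dyadic and comparable with $\ep^{1/(1+\zeta_2-\zeta_3)}$.
\end{proof}

Define the Gaussian random variables, independent of $\Fc_{s_0}$,
\[
  \xi_j=\int_{s_0}^ta(s)\,d\beta_j(s),\qquad
  \xi_j'=\int_{s_0}^t(t-s)a(s)\,d\beta_j(s).
\]

\begin{proposition}\label{p:expansion}
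For every $F$ we have $\E|\pi_F(u(t)-u^0)|\lesssim\ep^{1/2}$. Moreover there is an $\Fc_{s_0}$--measurable $Y^0\in F$ such that
\begin{equation}\label{e:Y}
  Y=Y^0+\sum_j\Bigl(\xi_j\,\pi_Fe_j-\xi_j'\,\pi_F\bigl(L_ju^0+\nu|k_j|^2e_j\bigr)\Bigr)
\end{equation}
satisfies $\E|\pi_Fu(t)-Y|\lesssim\ep^{1+\gamma}$.
\end{proposition}
\begin{proof}
The first claim follows from \eqref{e:weakinc}. For the second, let $\phi$ run over an orthonormal basis of $F$ in Definition~\ref{d:sol}. By Lemma~\ref{l:quadratic}, at a cost $\ep^\gamma$ for each $s$, we replace $Q_\phi(u(s))$ with
\[
  Q_\phi(u^0)-\scalar{B(u^0,z(s))+B(z(s),u^0),\phi}.
\]
By \eqref{e:weakinc}, at a cost $\ep$, we replace $u(s)$ with $u^0+z(s)$ in the viscous term. Finally we integrate in $s$ and use $\int_{s_0}^tz(s)\,ds=\sum_j\xi_j'e_j$.
\end{proof}

\section{Existence of densities}\label{s:densities}

In this section we assume \eqref{a:active}--\eqref{a:exponents}, and functions on $H$ that appear under $\E$ or $\Prob$ are evaluated at $u(t)$. Let $\Vc$ be the family of the vector fields $u\mapsto e_j$ and $u\mapsto L_ju$. For $V\in\Vc$, the derivative $\partial_V$ along $V$ maps polynomials to polynomials. A \emph{word} is a finite, possibly empty, composition of such derivatives.

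\subsection{Integration by parts}

For $\delta\in(0,1]$ we say that $g\in C^2(\R^d)$ \emph{has scale $\delta$} if $\|D^ig\|_\infty\lesssim\delta^{-i}$ for $i=0,1,2$. The next lemma gains a power of $\delta$ over the trivial bound $\delta^{-1}$. Set
\[
  \kappa=\frac{2\gamma-1}{2\gamma+5}>0.
\]

\begin{lemma}\label{l:ibp}
Let $\Phi:F_0\to\R^d$ be a polynomial map, let $V\in\Vc$ have index $j$, and let $F\supset F_0+L_j^\star F_0$. There is a uniform $C$ with the following property. If $K\ge1$, $\chi\in C^1(F)$ is supported in the ball of radius $K$, $\|\chi\|_{C^1}\le K$, and $g$ has scale $\delta$, then
\[
  \bigl|\E[\chi\,\partial_V(g\circ\Phi)]\bigr|\lesssim K^C\delta^{\kappa-1}.
\]
\end{lemma}
\begin{proof}
Multiply $g\circ\Phi$ by a smooth cut--off equal to $1$ on the ball of radius $K+1$ of $F_0$, and supported in the ball of radius $K+2$. This gives a function $G$ on $F_0$ with $\|D^iG\|_\infty\lesssim K^C\delta^{-i}$, $i\le2$, and
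\[
  \chi\,\partial_V(g\circ\Phi)(u)=b(u)\cdot\nabla G(\pi_{F_0}u),\qquad b=\chi\,\pi_{F_0}V.
\]
Here $b$ is a function of $\pi_Fu$, with $C^1$ norm $\lesssim K^2$. Let $Y$ be given by Proposition~\ref{p:expansion} for the space $F_0$. Then, with a larger $C$,
\[
  \E\bigl|b(u(t))\cdot\nabla G(\pi_{F_0}u(t))-b(u^0)\cdot\nabla G(Y)\bigr|
  \lesssim K^C\bigl(\ep^{1/2}\delta^{-1}+\ep^{1+\gamma}\delta^{-2}\bigr).
\]

Now condition on $\Fc_{s_0}$ and on the increments after $s_0$ of all $\beta_i$ with $i\ne j$. The pair $(\ep^{-1/2}\xi_j,\ep^{-3/2}\xi_j')$ is Gaussian, with covariance form
\[
  (x,y)\mapsto\int_0^1(x+yr)^2a(t-\ep r)^2\,dr.
\]
For $x^2+y^2=1$ the set $\{r\in[0,1]:|x+yr|<c\}$ has measure $O(c)$. Hence by \eqref{a:active} this form is bounded from below by a uniform constant. By Gaussian integration by parts, the conditional means of $\partial_{\xi_j}G(Y)$ and $\partial_{\xi_j'}G(Y)$ are $\lesssim\ep^{-3/2}\|G\|_\infty$. By \eqref{e:Y}, $\pi_{F_0}V(u^0)\cdot\nabla G(Y)$ is a combination of these two derivatives with bounded deterministic coefficients. Since $\chi(u^0)$ is $\Fc_{s_0}$--measurable,
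\[
  \bigl|\E[\chi\,\partial_V(g\circ\Phi)]\bigr|
  \lesssim K^C\bigl(\ep^{-3/2}+\ep^{1/2}\delta^{-1}+\ep^{1+\gamma}\delta^{-2}\bigr).
\]
With $\ep=\ep_0\delta^{4/(2\gamma+5)}$ each of the three terms is $\lesssim\delta^{\kappa-1}$.
\end{proof}

For $R\ge1$ we write $\psi_R=\psi(\pi_Fu/R)$, where $0\le\psi\le1$ is smooth, compactly supported, and equal to $1$ on the unit ball of $F$. By \eqref{a:structure}, $\E[1-\psi_R]\lesssim R^{-1}$.

\subsection{Small ball estimates}

Lemma~\ref{l:ibp} involves only the first brackets. Longer brackets enter through the following induction, which needs no further regularity.

\begin{lemma}\label{l:smallball}
For every polynomial $P$ and every word $W$ there is a uniform $r>0$ such that for all $\delta\in(0,1]$,
\[
  \Prob\bigl[|P|\le\delta,\ |WP|>\delta^r\bigr]\lesssim\delta^r.
\]
\end{lemma}
\begin{proof}
For the empty word take $r=1$. For $W=\partial_V$ apply Lemma~\ref{l:ibp} with $\Phi=P$, $g(x)=\arctan(x/\delta)$ and $\chi=\psi_R\,\partial_VP$. After multiplication by $\delta$ we get
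\[
  \E\Bigl[\psi_R\frac{(\partial_VP)^2}{1+(P/\delta)^2}\Bigr]\lesssim R^C\delta^\kappa.
\]
Thus the probability in the statement is $\lesssim R^{-1}+R^C\delta^{\kappa-2r}$. Take $R=\delta^{-r}$ and $r=\kappa/(C+3)$.

For $W=\partial_VW'$, let $r'$ be the exponent for $(P,W')$ and $r''\le1$ the one for $(W'P,\partial_V)$. With $r=r'r''$ the event in the statement is contained in
\[
  \{|P|\le\delta,\ |W'P|>\delta^{r'}\}\cup\{|W'P|\le\delta^{r'},\ |\partial_VW'P|>\delta^{r'r''}\},
\]
and the claim follows by induction on the length of $W$.
\end{proof}

\subsection{Proof of the density theorems}

\begin{proposition}\label{p:criterion}
Let $\Phi$ be a polynomial map with values in $\R^d$. Let $V_1,\dots,V_m\in\Vc$, and let $J$ be the $d\times m$ matrix with columns $\partial_{V_i}\Phi$. Suppose that the constant $1$ is a finite linear combination of functions $WP$, where $W$ is a word and $P$ is a $d\times d$ minor of $J$. Then $\Phi(u(t))$ has a density, and $\|f\|_{B^\alpha_{1,\infty}}\le C$ for this density $f$, with uniform $\alpha,C>0$.
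\end{proposition}
\begin{proof}
Let $D=\det(JJ^\star)$, which is the sum of the squares of the minors. If $D\le\delta^2$, all minors are at most $\delta$ in absolute value. On the other hand, at every point one of the finitely many $|WP|$ in the assumption is larger than a fixed positive constant. By Lemma~\ref{l:smallball} there is $r\in(0,1]$ such that
\[
  \Prob[D\le1/R]\lesssim R^{-r},\qquad R\ge1.
\]

Let $N=J^\star\operatorname{adj}(JJ^\star)$. This matrix has polynomial entries and $JN=D\,I$. Therefore on $\{D>0\}$,
\[
  (\partial_kg)\circ\Phi=\sum_{i=1}^m\frac{N_{ik}}{D}\,\partial_{V_i}(g\circ\Phi).
\]
Take $F$ large enough to carry all these polynomials and to satisfy the assumption of Lemma~\ref{l:ibp} for each $V_i$. Let $\chi_0=\psi_R\,\vartheta(RD)$, where $0\le\vartheta\le1$ is smooth, vanishes on $[0,\frac12]$, and equals $1$ on $[1,\infty)$. Then $\E[1-\chi_0]\lesssim R^{-r}$, and Lemma~\ref{l:ibp} applies to $\chi=\chi_0N_{ik}/D$ with $K\lesssim R^C$. For $g$ of scale $\delta$ we obtain
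\begin{equation}\label{e:gain}
  \bigl|\E[(\partial_kg)(\Phi)]\bigr|\lesssim R^{-r}\delta^{-1}+R^C\delta^{\kappa-1}\lesssim\delta^{\alpha-1},
\end{equation}
by the choice $R=\delta^{-\kappa/(C+r)}$ and $\alpha=r\kappa/(C+r)$.

Let $\mu$ be the law of $\Phi(u(t))$, and let now $\rho$ be a mollifier on $\R^d$. For a test function $\varphi$ write $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$. The convolution of $\varphi_\delta$ with a function bounded by $1$ has scale $\delta$. Hence, by duality, \eqref{e:gain} gives $\|\partial_k\varphi_\delta\star\mu\|_1\lesssim\delta^{\alpha-1}$. Since $\partial_\delta\rho_\delta=-\sum_k\partial_k(y_k\rho)_\delta$, we conclude that
\[
  \|\partial_\delta(\rho_\delta\star\mu)\|_1+\|\nabla(\rho_\delta\star\mu)\|_1\lesssim\delta^{\alpha-1}.
\]
So $\rho_\delta\star\mu$ converges in $L^1$ to a density $f$ of $\mu$, and $\|f-\rho_\delta\star\mu\|_1\lesssim\delta^\alpha$. Taking $\delta=|y|$ we get $\|f(\cdot+y)-f\|_1\lesssim|y|^\alpha$.
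\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:scalar} and~\ref{t:vector}]
For $h\in\Tc$ and $V(u)=L_ju$ we have $[\partial_h,\partial_V]=\partial_{L_jh}$. Hence for every $h\in\Rc$ the derivative $\partial_h$ is a linear combination of non--empty words.

In Theorem~\ref{t:scalar} let $P$ have degree $n\ge1$. Since $\pi_F\Rc=F$, there are $h_1,\dots,h_n\in\Rc$ such that $\partial_{h_1}\cdots\partial_{h_n}P$ is a non--zero constant. So $1$ is a linear combination of functions $W\partial_VP$, and Proposition~\ref{p:criterion} applies with $\Phi=P$.

In Theorem~\ref{t:vector} take $\Phi=\pi_F$. By \eqref{a:rank} there are $V_1,\dots,V_d\in\Vc$ such that $\det J$ is not the zero polynomial. Since $\Rc=\Tc$, some iterated derivative of $\det J$ along $\Rc$, possibly of order zero, is a non--zero constant. Again Proposition~\ref{p:criterion} applies.
\end{proof}

Corollary~\ref{c:modes} now follows from Lemmas~\ref{l:twelve} and~\ref{l:rank} in the appendix.

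\section{Sharpness of the exponents}

Here we prove Theorem~\ref{t:sharp}. We first steer a smooth planar flow by small adapted kicks at the times $t_n$. We then replace each kick with an unforced H\"older continuous Euler flow on $I_n$. Throughout the section
\begin{equation}\label{e:mu}
  0<\theta<\frac13,\qquad \frac{1+\theta}{1-\theta}<\mu<2.
\end{equation}

\subsection{A quantitative gluing lemma}

We use the Iterative Proposition of \cite[Section 2.2]{DerHaf2022}, applied successively for $q=0,1,\dots$, on the unit torus. It gives the following statement, where $M_0$ is a universal constant. Let
\[
  0<\beta<\frac13,\qquad1<b<\frac{1-\beta}{2\beta},\qquad
  0<\gamma_0<\frac{(b-1)(1-\beta-2\beta b)}{b+1}.
\]
Let $\alpha_0>0$ be small enough and $A$ large enough, independently of $T$, and set $\lambda_q=2\pi\lceil A^{b^q}\rceil$. Let $(v_0,R_0)$ be a smooth solution on $[0,T]$ of
\[
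  \partial_tv+\Div(v\otimes v)+\nabla p=\Div R,\qquad\Div v=0,
\]
such that $R_0=0$ outside $(\frac25T,\frac35T)$ and
\begin{equation}\label{e:start}
  \|R_0\|_{C^0}\le\lambda_1^{-2\beta}\lambda_0^{-\gamma_0-3\alpha_0},\quad
  \|v_0\|_{C^1}\le M_0\lambda_0^{1-\beta},\quad
  \|v_0\|_{C^0}\le1-\lambda_0^{-\beta}.
\end{equation}
Then there are smooth solutions $(v_q,R_q)$ such that $R_q\to0$ uniformly, $v_q=v_0$ on $[0,\frac T3]\cup[\frac{2T}3,T]$, and
\begin{equation}\label{e:increments}
  \|v_{q+1}-v_q\|_{C^0}+\lambda_{q+1}^{-1}\|v_{q+1}-v_q\|_{C^1}\le M_0\lambda_{q+1}^{-\beta}.
\end{equation}
The norms are spatial, and uniform in time. Higher derivatives of $v_0$ enter only through the constants of property (vii) in \cite{DerHaf2022}. Below they are all bounded by fixed constants.

\begin{lemma}\label{l:glue}
Assume \eqref{e:mu}, and let $(K_N)_{N\ge0}$ be given. There is $T_0>0$ with the following property. Let $T\le T_0$, and let $v^-,v^+$ be smooth zero mean solutions of the unforced Euler equations on $[0,T]$ with
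\[
  \|v^\pm\|_{C^N}\le K_N\quad(N\ge0),\qquad\|v^--v^+\|_{C^1}\le K_0T^\mu.
\]
Then there is a continuous weak solution $v$ of the unforced Euler equations such that $v(0)=v^-(0)$, $v(T)=v^+(T)$, and $\|v-v^+\|_{C^\theta}\le1$.
\end{lemma}
\begin{proof}
By a rescaling that depends only on $K_0$, we may work on the unit torus with $\|v^\pm\|_{C^0}\le\frac12$. It is then enough to show that $\|v-v^+\|_{C^\theta}\to0$ as $T\to0$, uniformly in $v^\pm$. Let $\chi$ be a cut--off in time, equal to $1$ before $\frac25T$ and to $0$ after $\frac35T$, with $|\chi'|\le C/T$. Let $\Div^{-1}$ be the usual symmetric right inverse of the divergence. Set $w=v^--v^+$ and
\[
  v_0=v^++\chi w,\qquad R_0=\chi'\Div^{-1}w-\chi(1-\chi)\,w\otimes w.
\]
This pair solves the system above, and $\|R_0\|_{C^0}\le CT^{\mu-1}$.

By \eqref{e:mu}, $(\mu-1)(1-\theta)>2\theta$. So we can choose $\beta>\theta$, $b$, $\gamma_0$ and $\alpha_0$ admissible and such that
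\[
  (\mu-1)(1-\beta)>2\beta b+\gamma_0+3\alpha_0.
\]
Take $A=T^{-1/(1-\beta)}$. Notice that $T$ is then much longer than the first gluing time $\lambda_0^{\beta-1-3\alpha_0}$ of the scheme. For small $T$ the conditions \eqref{e:start} hold. By \eqref{e:increments} and interpolation, $v_q$ converges in $C^\theta$ to a weak solution $v$, and
\[
  \|v-v^+\|_{C^\theta}\le CT^\mu+C\sum_{q\ge1}\lambda_q^{\theta-\beta}.
\]
The right hand side vanishes as $T\to0$.
\end{proof}

\subsection{Kicked planar flows}

Fix a space $F$ of planar fields. Let $c_n\in F$, $n\ge1$, be $\Fc_{t_n}$--measurable with $\|c_n\|_2\le2^{-n\mu}$, where $(\Fc_s)$ is the filtration of the noise. Set $\zeta(s)=\eta(s)+\sum_{t_n\le s}c_n$. Let $\bar u=\zeta+w$, where $w$ is the planar solution of
\[
  \partial_sw+B(w+\zeta,w+\zeta)=0,\qquad w(0)=0.
\]
Thus $\bar u$ solves the stochastic Euler equations between the times $t_n$, and jumps by $c_n$ at $t_n$. Since $\bar u(t_n-)$ does not depend on $c_n,c_{n+1},\dots$, the kicks can be defined recursively.

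The path $\zeta$ lies in a fixed finite dimensional subspace of $\Tc$, and its norm is at most $Z=1+\sup_{[0,1]}\|\eta\|_2$. The vorticity of $w$ is transported by $w+\zeta$, with source $-(w+\zeta)\cdot\nabla\operatorname{curl}\zeta$. By Gronwall's lemma it is bounded by $CZe^{CZ}$. Since $Z$ has Gaussian tails,
\begin{equation}\label{e:moments}
  \E\sup_{[0,1]}\|\bar u\|_{C^\theta}^p<\infty\qquad\text{for all }p.
\end{equation}
By the classical two dimensional theory \cite{MajBer2002}, $w$ is global and smooth in space. Up to any time, each $C^N$ norm of $w$ and of $\partial_sw$ is bounded in terms of $N$ and of the supremum of $\|\eta\|_2$ up to that time.

\begin{lemma}\label{l:realise}
There are deterministic numbers $Z_n\to\infty$ with the following property. If $c_n=0$ whenever $\sup_{[0,t_n]}\|\eta\|_2>Z_n$, then there is a $C^\theta$ solution $u$ with $u(1)=\bar u(1)$.
\end{lemma}
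\begin{proof}
The noise vanishes on $I_n$. On this interval let $v^+=\bar u$, and let $v^-$ be the smooth Euler flow issued from $\bar u(t_n-)$. Suppose that $\sup_{[0,t_n]}\|\eta\|_2\le L$, with $L$ an integer. Then all $C^N$ norms of $v^\pm$ are bounded in terms of $L$ and $N$. By the stability of smooth solutions, $\|v^--v^+\|_{C^1}\le C(L)|I_n|^\mu$. Hence Lemma~\ref{l:glue} applies as soon as $n\ge n(L)$. Let $Z_n$ be the largest $L\le n$ with $n(L)\le n$, and $Z_n=-1$ if there is none.

If $c_n\ne0$, let $u$ on $I_n$ be a solution $v$ given by Lemma~\ref{l:glue}. At all other times let $u=\bar u$. The set of triples $(v^-,v^+,v)$ that satisfy the conclusion of the lemma is closed, when $v$ is given the uniform topology. Its sections are compact, by the equation and the Ascoli--Arzel\`a theorem. So $v$ can be chosen as a Borel function of $(v^-,v^+)$ \cite[Theorem 18.18]{Kec1995}. It is then $\Fc_{t_n}$--measurable, and $u$ is adapted.

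By construction $u$ has no jumps and solves \eqref{e:nse} on $[0,1)$, and $\|u-\bar u\|_{C^\theta}\le1$. Being bounded, $u$ has by the equation a weak limit at time $1$. This limit is $\bar u(1)$, because $u=\bar u$ outside the intervals $I_n$. The moment bounds follow from \eqref{e:moments}.
\end{proof}

In what follows a kick is understood to be suppressed when $\sup_{[0,t_n]}\|\eta\|_2>Z_n$. Almost surely this happens only finitely many times. We fix $\sigma<\frac12$, write $\ep=2^{-n}$, and allow the constants in $O(\cdot)$ to be random, but independent of $n$. Since $\eta$ is $\sigma$--H\"older continuous and $\mu>1$, we have in $L^2$, for $s\in[t_n,1]$,
\begin{equation}\label{e:path}
  \bar u(s)=\bar u(t_n)+\eta(s)-\eta(t_n)+O(\ep)=\bar u(t_n)+O(\ep^\sigma).
\end{equation}

For a unit vector $\phi\in F$ we predict the final value of $\scalar{\bar u,\phi}$ by means of
\[
  p_n^\phi(v)=\scalar{v,\phi}+2^{-n}Q_\phi(v).
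\]
Given $h\le\ep^\mu$, \emph{rounding $\phi$ to $h\Z$ at time $t_n$} means the following. We let $g_n$ be a point of $h\Z$ nearest to $p_n^\phi(\bar u(t_n-))$, and we take
\[
  c_n=\bigl(g_n-p_n^\phi(\bar u(t_n-))\bigr)\phi.
\]
Then $\|c_n\|_2\le\ep^\mu$ and, unless the kick is suppressed,
\begin{equation}\label{e:round}
  p_n^\phi(\bar u(t_n))=g_n+O(\ep^{1+\mu}).
\end{equation}

\subsection{An atomic mode}

\begin{proof}[Proof of Theorem~\ref{t:sharp}(1)]
Since $\theta<\frac15$, we can choose $\mu$ as in \eqref{e:mu} and $\sigma<\frac12$ such that $\mu<1+\sigma$. Let $F=\R\phi$ and $h_n=2^{-\lceil n\mu\rceil}$. At each time $t_n$ round $\phi$ to $h_n\Z$.

The mode $\phi$ is not forced, so $\frac{d}{ds}\scalar{\bar u,\phi}=Q_\phi(\bar u)$ on $(t_n,t_{n+1})$. By \eqref{e:path} and \eqref{e:round}, for all large $n$,
\[
  p_{n+1}^\phi(\bar u(t_{n+1}-))=p_n^\phi(\bar u(t_n))+O(\ep^{1+\sigma})=g_n+O(\ep^{1+\sigma}).
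\]
Now $g_n\in h_{n+1}\Z$ and $\ep^{1+\sigma}=o(h_{n+1})$. Hence $g_{n+1}=g_n$ for all large $n$. By \eqref{e:round}, $g_n\to\scalar{\bar u(1),\phi}$, which is therefore a dyadic rational. Lemma~\ref{l:realise} concludes the proof.
\end{proof}

\subsection{A singular joint law}

\begin{proof}[Proof of Theorem~\ref{t:sharp}(2)]
Let $F_0\subset\Tc$ be any space of planar fields of dimension $2m+1$. Set $F=F_0+\sum_jL_j^\star F_0$, which is again planar, and identify $F$ with $\R^d$ by an orthonormal basis. For each $x\in F$ choose a unit vector $\phi_x\in F_0$ such that
\[
  \scalar{e_j,\phi_x}=\scalar{L_jx,\phi_x}=0,\qquad j=1,\dots,m.
\]
This is possible because there are only $2m$ conditions. Fix $\mu$ as in \eqref{e:mu}, and $\sigma$ so close to $\frac12$ that
\begin{equation}\label{e:sigma}
  1+2\sigma-\mu>d\bigl(\tfrac12-\sigma\bigr).
\end{equation}

We kick only when $n$ is a power of $2$. For such $n$ let $x$ be a point of $\ep^{1/2}\Z^d$ nearest to $\pi_F\bar u(t_n-)$, and round $\phi=\phi_x$ to $\ep^\mu\Z$. Since $L_j^\star\phi\in F$,
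\[
  \scalar{L_j\bar u(t_n),\phi}=\scalar{\pi_F\bar u(t_n)-x,L_j^\star\phi}=O(\ep^{1/2}).
\]
So, when we insert \eqref{e:path} in the quadratic form $Q_\phi$, the term linear in the noise is $O(\ep^{1/2+\sigma})$. Therefore
\[
  Q_\phi(\bar u(s))=Q_\phi(\bar u(t_n))+O(\ep^{2\sigma}),\qquad s\in[t_n,1].
\]
The direction $\phi$ is not forced, and the later kicks add up to $O(\ep^{2\mu})$. By \eqref{e:round} and \eqref{e:path}, $X=\pi_F\bar u(1)$ satisfies, for large $n$,
\[
  \scalar{X,\phi_x}=g_n+O(\ep^{1+2\sigma}),\qquad|X-x|=O(\ep^\sigma).
\]

For an integer $C$ consider the deterministic sets
\[
  S_n^C=\bigcup_{x\in\ep^{1/2}\Z^d}\bigl\{y\in F:\ |y-x|\le C\ep^\sigma,\
  \dist(\scalar{y,\phi_x},\ep^\mu\Z)\le C\ep^{1+2\sigma}\bigr\}.
\]
We have shown that almost surely $X\in\bigcup_C\liminf_iS_{2^i}^C$. A fixed ball meets $O(\ep^{-d/2})$ of the sets that make up $S_n^C$, and each of them has volume $O(\ep^{d\sigma+1+2\sigma-\mu})$. By \eqref{e:sigma} the volume of $S_n^C$ within the ball tends to zero. By Fatou's lemma $\liminf_iS_{2^i}^C$ is a Lebesgue null set. Hence the law of $X$ is singular, and Lemma~\ref{l:realise} concludes the proof.
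\end{proof}

\appendix
\section{Technical computations}

We verify the algebraic conditions of Corollary~\ref{c:modes}. The computations are similar to those of \cite{Rom2004}, except that one factor of each product has to be a forced mode.

By bilinearity we may complexify. For $b\perp p$, $c\perp l$ and $k=p+l\ne0$, the symmetrised product $B(e,h)+B(h,e)$ of $e=b\,\mathrm{e}^{\mathrm{i}p\cdot x}$ and $h=c\,\mathrm{e}^{\mathrm{i}l\cdot x}$ is
\begin{equation}\label{e:product}
  \mathrm{i}\,P_k\bigl[(b\cdot l)c+(c\cdot p)b\bigr]\mathrm{e}^{\mathrm{i}k\cdot x},
\end{equation}
where $P_k$ is the projection onto $k^\perp$.

Let $p$ and $l$ be non--parallel, with unit normal $n$. The choice $b=n$, $c=n\times l$ gives a non--zero multiple of $n$. The choice $b=n\times p$, $c=n\times l$ gives a non--zero multiple of $(|l|^2-|p|^2)\,n\times k$. Hence
\begin{equation}\label{e:span}
  p\nparallel l,\ |p|\ne|l|\quad\Longrightarrow\quad
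  H_{p+l}\subset\Span\{B(e,h)+B(h,e):e\in H_p,\ h\in H_l\}.
\end{equation}

\begin{lemma}\label{l:twelve}
If the coordinate unit vectors are forced, then $\Rc=\Tc$.
\end{lemma}
\begin{proof}
Let $k$ be the sum of two orthogonal signed coordinate vectors, and let $n$ be a coordinate vector orthogonal to both. By the first choice above, $n\,\mathrm{e}^{\mathrm{i}k\cdot x}$ is in the complexification of $\Rc$.

Use \eqref{e:product} with $p=n$, $l=k$ and $c=n$. The choices $b=n\times k$ and $b=k$ give the independent vectors $n\times k$ and $P_{k+n}(2n+k)$. So $H_{k+n}\subset\Rc$. Then $H_k\subset\Rc$ by \eqref{e:span} with $p=-n$ and $l=k+n$.

Now let $k$ have at least two non--zero coordinates and $\sum_i|k_i|\ge3$. Let $l$ be obtained by moving a largest coordinate of $k$ one step towards $0$. Then $l$ still has two non--zero coordinates, and \eqref{e:span} applies with $p=k-l$. By induction on $\sum_i|k_i|$ we get $H_k\subset\Rc$. Finally, if $k$ lies on an axis, apply \eqref{e:span} with a coordinate vector $p\perp k$ and $l=k-p$.
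\end{proof}

\begin{lemma}\label{l:rank}
If there are infinitely many forced wave vectors outside each line through the origin, then every $F$ satisfies \eqref{a:rank} for some $v\in\Tc$.
\end{lemma}
\begin{proof}
By enlarging $F$ we may assume that it is the sum of the spaces $H_k$ with $|k|\le r$. We choose forced vectors $p_i$, modes $e_{j_i}\in H_{p_i}$ and fields $h_i$ recursively, so that the vectors $\pi_FL_{j_i}h_i$ are linearly independent.

Suppose that the vectors chosen so far do not span $F$, and take $|k|\le r$ such that $H_k$ is not in their span. Take a forced $p_i\nparallel k$ with $|p_i|>|p_{i-1}|+3r$, where $p_0=0$. Changing the sign of $p_i$ if necessary, we have $|p_i|\ne|k-p_i|$. By \eqref{e:span} there are $e_{j_i}\in H_{p_i}$ and $h_i\in H_{k-p_i}$ such that $\pi_FL_{j_i}h_i$ lies outside the span. The procedure stops with a basis of $F$.

For $i\ne i'$ all wave vectors of $L_{j_i}h_{i'}$ have length larger than $r$. Hence $v=\sum_ih_i$ satisfies $\pi_FL_{j_i}v=\pi_FL_{j_i}h_i$ for every $i$, and \eqref{a:rank} holds.
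\end{proof}

\end{document}
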